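\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{hypothesis}{LDC Hypothesis}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Chain}{\mathsf{Chain}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}

\title{The Exact Length Exponent of Relaxed Locally Decodable Codes,\\ Unless Short Locally Decodable Codes Exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Relaxed Locally Decodable Code (RLDC) $C\colon\zo^n\to\Sigma^m$ lets a decoder read $q$ symbols of a corrupted codeword and either recover a chosen message bit or report an error. The shortest RLDCs are known to have length $n^{1+\Theta(1/q)}$, but the exponent has not been identified for any $q\ge3$.

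We identify it for every $q$, over constant-size alphabets and for small constant error, unless standard constant-query Locally Decodable Codes (LDCs) of polynomial length exist. We construct RLDCs of length $\tO(n^{1+1/(\lceil q/2\rceil-1)})$. Our main theorem turns \emph{any} RLDC that is shorter by a polynomial factor into a constant-query LDC of polynomial length. It allows non-linear codes, adaptive decoders and imperfect completeness. For every even $q$ we also prove the converse, so the condition on LDCs cannot be avoided. The same results hold for insertions and deletions. Unconditionally, the construction separates RLDCs from LDCs for every odd $q$, which was known only for $q=3$.

We also study the ``phase transition'' for binary RLDCs with perfect completeness and error below $1/2$. Six queries suffice for polynomial length. In contrast, every non-adaptive $3$-query RLDC, linear or not, yields a $3$-query LDC with comparable parameters.
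\end{abstract}

\section{Introduction}

A Locally Decodable Code (LDC) \cite{KT00} encodes $n$ bits into $m$ symbols so that each message bit can be recovered by reading $q$ symbols, even after a constant fraction of the codeword is corrupted. For $q=2$ the length must be exponential \cite{KdW04}. For constant $q\ge3$ the best lower bound is $m=\widetilde\Omega(n^{q/(q-2)})$ \cite{KdW04,AGKM23,BHKL25,JM25}, and all known constructions have super-polynomial length \cite{Yek08,Efr12,BPP26}. Whether polynomial length is possible is the central open problem of the area.

Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan \cite{BGH06} showed that far shorter codes exist if the decoder may give up when it notices corruption.

\begin{definition}\label{def:rldc}
Let $0<s<c\le1$. A code $C\colon\zo^n\to\Sigma^m$ is a $(q,\delta,c,s)$-\emph{Relaxed Locally Decodable Code} (RLDC) if it has a randomized, possibly adaptive, $q$-query decoder $\Dec$ with outputs in $\{0,1,\bot\}$ such that, for all $x\in\zo^n$ and $i\in[n]$:
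\begin{enumerate}
\item (Completeness) $\Pr[\Dec(i,C(x))=x_i]\ge c$.
\item (Relaxed decoding) $\Pr[\Dec(i,y)=1-x_i]\le s$ whenever $y$ differs from $C(x)$ in at most $\delta m$ positions.
\end{enumerate}
It is an \emph{Insdel RLDC} if the second condition holds for every $y$ obtained from $C(x)$ by at most $2\delta m$ insertions and deletions. A query past the end of $y$ returns a blank.
\end{definition}

The case $c=1$ is called \emph{perfect completeness}. It gives the weak $(q,\delta,1-s)$-RLDCs of Block, Blocki, Cheng, Grigorescu, Li, Zheng and Zhu \cite{BBC23}. Throughout, $q,\delta,c,s$ and $|\Sigma|$ are constants.

RLDCs of length $n^{1+O(1/q)}$ exist \cite{BGH06,AS21}. Following \cite{GL21,DGL21}, Goldberg, Gur and Saraogi proved a lower bound of $n^{1+\Omega(1/q)}$, first for non-adaptive decoders \cite{GGS25} and then in general \cite{GGS26}. These bounds do not meet at any given $q$. Block et al.\ \cite{BBC23} proved that binary $2$-query RLDCs with $c=1$ and $s<1/2$ have exponential length. They asked at which $q$ the length becomes polynomial, and how it behaves for $3$, $4$ and $5$ queries. Gur, Minzer, Weissenberg and Zheng \cite{GMWZ25} later built $3$-query RLDCs of length $\tO(n^2)$ over a large constant alphabet. No matching lower bound was known, even conditionally.

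\subsection{Our results}

Our main result is a reduction from relaxed to standard local decoding. Earlier reductions require the error $s$ to be exponentially small in $q\log|\Sigma|$ \cite{GKMM25,CLM26}, or require $q=|\Sigma|=2$ \cite{BBC23}. Ours applies to every RLDC, for a suitable $W$.

\begin{theorem}\label{thm:main}
Let $C\colon\zo^n\to\Sigma^m$ be a $(q,\delta,c,s)$-RLDC, and let $W\ge1$ be an integer with
\[
q<(2W+1)(1-s/c).
\]
Then there is a binary $(d,\delta',1/2+\eps')$-LDC of length at most $m/\kappa$ that encodes at least $\lfloor \kappa n/m^{1-1/W}\rfloor$ bits. The constants $d,\delta',\eps',\kappa>0$ depend only on $q,\delta,c,s,W,|\Sigma|$.
\end{theorem}

We complement it with a construction. The case $r=1$ of part (a) is the result of \cite{GMWZ25}, whose decodable PCP we use as a black box.

\begin{theorem}\label{thm:upper}
Let $s\in(0,1)$. In each of the following cases there are constants $\delta>0$ and $\Sigma$, and non-adaptive $(q,\delta,1,s)$-RLDCs with $m=\tO(n^{1+1/r})$:
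\begin{enumerate}
\item[(a)] $r\ge1$ and $q=2r+1$;
\item[(b)] $q\ge7$ and $r=\lceil h/(1-s)\rceil-2$, where $h=\lfloor(q-3)/2\rfloor$.
\end{enumerate}
\end{theorem}

The two theorems match, unless standard LDCs can have polynomial length.

\begin{hypothesis}
For all constants $d,\delta,\eps>0$, a binary $(d,\delta,1/2+\eps)$-LDC of length at most $m$ encodes only $m^{o(1)}$ bits.
\end{hypothesis}

Let $s_q=2/(q+2)$ for odd $q$, and $s_q=1/(q+1)$ for even $q$.

\begin{corollary}\label{cor:exact}
Assume the LDC Hypothesis. The following hold for both Hamming and Insdel RLDCs.
\begin{enumerate}
\item[(a)] If $q\ge3$ and $s/c<s_q$, then every $(q,\delta,c,s)$-RLDC has
\[
m\ \ge\ n^{1+\frac{1}{\lceil q/2\rceil-1}-o(1)},
\]
and this exponent is attained for suitable $\delta$ and $\Sigma$. If $q=2$ and $s/c<s_2$, then $m=n^{\omega(1)}$.
\item[(b)] For any fixed $s<c$, the best exponent over all $\delta$ and $\Sigma$ is $1+(2(1-s/c)+o(1))/q$ as $q\to\infty$.
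\end{enumerate}
\end{corollary}

Since $s_3=2/5$, part (a) covers three queries with the usual parameters $c=1$ and $s=1/3$. Improving the length in \cite{GMWZ25} to $n^{1.99}$ would therefore produce constant-query LDCs of polynomial length. The exponent in part (a) is the same one that Kerenidis and de Wolf \cite{KdW04} obtained as a lower bound for standard LDCs. Table~\ref{tab} lists the first values.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccccc}
$q$ & 3&4&5&6&7&8\\\hline
RLDC lower bound of \cite{GGS25} (non-adaptive) & $5/4$&$6/5$&$7/6$&$8/7$&$9/8$&$10/9$\\
RLDC lower bound under the LDC Hypothesis & $2$&$2$&$3/2$&$3/2$&$4/3$&$4/3$\\
RLDC construction & $2$&$2$&$3/2$&$3/2$&$4/3$&$4/3$\\
Known LDC lower bound & $3$&$2$&$5/3$&$3/2$&$7/5$&$4/3$
\end{tabular}
\caption{Length exponents for small constant error.}\label{tab}
\end{table}

We do not prove the LDC Hypothesis, so the lower bounds in Corollary~\ref{cor:exact} are conditional. The next theorem shows that no weaker assumption would do.

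\begin{theorem}\label{thm:converse}
Suppose the LDC Hypothesis is false. Let $q=2r+2$ with $r\ge0$, and let $0<s<c<1$. There are constants $\delta,\gamma>0$ and $\Sigma$ such that, for infinitely many $n$, there is a $(q,\delta,c,s)$-RL\-DC with $m\le n^{1+1/r-\gamma}$ if $r\ge1$, and with $m\le n^{1/\gamma}$ if $r=0$.
\end{theorem}

Thus, for any one even $q$ and any $c<1$, the lower bound of Corollary~\ref{cor:exact}(a) is \emph{equivalent} to the LDC Hypothesis.

Ben-Sasson et al.\ asked whether RLDCs are provably shorter than LDCs. This was shown for $q=3$ in \cite{GMWZ25}, and \cite{CLM26} records the case $q>3$ as open.

\begin{corollary}\label{cor:sep}
Fix $s\in(0,1)$. For every odd $q\ge3$, and for every sufficiently large even $q$, there are $(q,\Omega(1),1,s)$-RLDCs over a constant alphabet that are shorter, by a factor $n^{\Omega(1)}$, than all $q$-query LDCs over constant alphabets.
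\end{corollary}

Finally, we consider the binary alphabet, where \cite{BBC23} posed the threshold question.

\begin{theorem}\label{thm:binary}
\leavevmode
\begin{enumerate}
\item[(a)] Let $C\colon\zo^n\to\zo^m$ be a non-adaptive $(q,\delta,1,s)$-RLDC with $s<2^{-\lfloor q/2\rfloor}$. Then there is a binary $(q,\Omega(1),1/2+\Omega(1))$-LDC of length $O(m)$ that encodes $\Omega(n)$ bits. In particular, $q=3$ and $s<1/2$ force $m=\widetilde\Omega(n^3)$.
\item[(b)] For every $\eps>0$ there are $\delta>0$ and binary linear non-adaptive $(6,\delta,1,3/8+\eps)$-RLDCs of polynomial length.
\end{enumerate}
\end{theorem}

Grigorescu, Kumar, Manohar and Mon \cite{GKMM25} proved the threshold in (a) for linear codes. For non-linear codes, Cheng, Li and Mao \cite{CLM26} needed $s<2^{-q}$. Both works show that $C$ itself is an LDC, whereas we pass to a related code. As for (b), \cite{GKMM25} achieve error $1/3$ with $15$ queries at length $n^{O(\log\log n)}$. They estimate that the polynomial-length codes of \cite{BGH06} need at least $10^7$ queries for error below $1/2$.

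Hence the first $q$ that allows polynomial length for binary RLDCs with $c=1$ and $s<1/2$ lies between $3$ and $6$. For non-adaptive decoders it is at least $4$, unless $3$-query LDCs of polynomial length exist.

\subsection{Overview of techniques}

\subsubsection{From Short RLDCs to Standard LDCs}

\paragraph{A thin window.} Fix an index $i$ and order the codeword positions by how often $\Dec(i,\cdot)$ reads them. Cut the $\delta m$ heaviest positions into $W$ windows whose sizes grow by factors of about $m^{1/W}$. A typical run must spend one query outside all windows, since an adversary can rewrite them completely. If $q\le2W$, some window then receives at most one query.

\paragraph{Removing the window.} When each run reads at most one symbol of a window, the adversary's best choice for that window can be made one symbol at a time. Its value can therefore be estimated by sampling, without reading the window. What remains is a verifier for $x_i$ that takes the $P$ heavier symbols as a certificate. It makes $O(1)$ queries, which are spread over $T\approx Pm^{1/W}$ lighter positions.

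\paragraph{Removing the certificates.} This is the main step. The certificate depends on the message, so an LDC decoder cannot know it. We fix a random reference message $x$ and hard-wire its certificates into the decoders. A new message $z$ is encoded by \emph{which of these certificates remain valid}. We resample $x$ subject to preserving the certificates selected by the ones of $z$. As long as these have total length $\ll n$, a typical unselected bit of $x$ flips with probability about $1/2$, and its hard-wired certificate is then rejected.

We can afford about $n/P$ certificates. Assigning $m/T$ of them to each bit of $z$ spreads the queries over the whole codeword. This leaves $nT/(Pm)\approx n/m^{1-1/W}$ bits.

\subsubsection{Constructions}

As in \cite{BGH06}, we arrange the message in a tree of blocks of depth $r$. Each tree edge carries a $2$-query decodable PCP, from which one reads a symbol of the parent's encoding together with a symbol of the child's encoding. The symbols read on consecutive edges are compared with each other. Only the root's encoding has to be queried directly, for a total of $2r+1$ queries. An LDC of polynomial length would supply one more level for one more query, and this gives Theorem~\ref{thm:converse}.

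\section{Open Questions}

\paragraph{Three queries.} Theorem~\ref{thm:converse} concerns even $q$. Can the bound $n^{2-o(1)}$ for $q=3$ be proved without the LDC Hypothesis?

\paragraph{The binary threshold.} We have narrowed the threshold but not determined it. Do four or five queries allow polynomial length with error below $1/2$? Does Theorem~\ref{thm:binary}(a) extend to adaptive $3$-query decoders?

\paragraph{Larger error.} For $s/c\ge s_q$ our bounds agree only as $q\to\infty$. What is the exponent for fixed $q$?

\subsection{Further discussion about related work}

\paragraph{Lower bounds.} Separating heavy from light positions goes back to \cite{KT00}. Grouping positions by weight at several scales is central to \cite{GL21,DGL21,GGS25}. Those works recover the message from a random sample of the codeword, while we extract an LDC. Our intermediate verifiers resemble the proofs of proximity of Gur and Rothblum \cite{GR18}. Merging message bits to improve smoothness has been used for linear codes \cite{HKM25}. The attack in Theorem~\ref{thm:binary}(a) copies the heavy positions from another codeword, as in \cite{BBC23,GKMM25}. Our contribution there is its analysis for non-linear codes.

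\paragraph{Constructions.} Decodable PCPs come from \cite{MR10,DH13}. Our Insdel codes use the self-matching strings of \cite{HS17}, together with the strategy of \cite{BBC23} of giving up upon misalignment. The $6$-query code follows the standard PCP route of parallel repetition and Fourier analysis \cite{Has01}, with Hadamard tables as in \cite{Kho01}.

\subsection{Organization}

Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:lower} proves Theorem~\ref{thm:main}. Section~\ref{sec:upper} proves Theorems~\ref{thm:upper} and~\ref{thm:converse} and the two corollaries. Section~\ref{sec:binary} proves Theorem~\ref{thm:binary}.

\section{Preliminaries}\label{sec:prelim}

We write $y[S]$ for the restriction of a string $y$ to a set $S$. The notations $\tO$ and $\widetilde\Omega$ hide polylogarithmic factors.

\begin{definition}
A code $C\colon\zo^n\to\Sigma^m$ is a $(d,\delta,\alpha)$-LDC if it has a $d$-query decoder that outputs $x_i$ with probability at least $\alpha$, for all $i$, all $x$, and all $y$ within Hamming distance $\delta m$ of $C(x)$. An algorithm reading a word of length $m$ is $(d,\Lambda)$-\emph{smooth} if it is non-adaptive, makes at most $d$ queries, and reads each position with probability at most $\Lambda/m$.
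\end{definition}

\begin{lemma}[\cite{KT00}]\label{lem:kt}
A $(d,\delta,1/2+\eps)$-LDC over $\Sigma$ has $(d,d/\delta)$-smooth decoders that recover each $x_i$ from each $C(x)$ with probability at least $1/2+\eps|\Sigma|^{-d}$.
\end{lemma}

\begin{theorem}[\cite{KdW04,AGKM23,BHKL25,JM25}]\label{thm:ldclb}
For constants $q\ge3$ and $\delta,\eps>0$, every binary $(q,\delta,1/2+\eps)$-LDC has $m=\widetilde\Omega(n^{q/(q-2)})$.
\end{theorem}

\begin{theorem}[Bri\"et, Dvir and Gopi \cite{BDG19}]\label{thm:bdg}
Let $F\colon\zo^\ell\to\zo^m$. Suppose that for each $a\in[\ell]$, some $(d,\Lambda)$-smooth algorithm recovers $z_a$ from $F(z)$ with probability at least $1/2+\eta$ for uniform $z$. Then there is a binary $(d,\Omega(1),1/2+\Omega(1))$-LDC of length $m$ that encodes $\lfloor\Omega(\ell)\rfloor$ bits. The implied constants depend only on $d,\Lambda,\eta$.
\end{theorem}

We use this result in the following form.

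\begin{lemma}\label{lem:avg}
Let $F\colon\zo^\ell\to\Sigma^m$. Let $A_1,\dots,A_\ell$ be $(d,\Lambda)$-smooth algorithms with Boolean output such that $\Pr[A_a(F(z))=z_a]\ge1/2+\eta$ for uniform $a$ and $z$. Then there is a binary $(d,\Omega(1),1/2+\Omega(1))$-LDC of length $O(m)$ that encodes $\lfloor\Omega(\ell)\rfloor$ bits. The implied constants depend only on $d,\Lambda,\eta,|\Sigma|$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ exceeds any given constant. Embed $\Sigma$ in $\F_2^e$ and replace each symbol by its Hadamard encoding. For fixed coins, $(-1)^{A_a}$ is a function of $de$ bits, some of which may be unused. Each Fourier character with a nonzero coefficient can be evaluated by reading one bit from each queried symbol. Choose one of the $2^{de}$ characters uniformly, and output a random sign whose mean is its value times its coefficient. This gives $(d,2^e\Lambda)$-smooth algorithms for a binary code, with average advantage at least $\eta'=2^{-de}\eta$.

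The set $S$ of indices with advantage at least $\eta'/2$ has size at least $\eta'\ell$. For each value of $z[S]$, fix the other bits of $z$ independently at random. By Hoeffding's inequality, the advantage of a given $a\in S$ falls below $\eta'/4$ with probability at most $\exp(-2^{|S|}\eta'^2/8)<1/|S|$. So some choice works for all $a\in S$, and Theorem~\ref{thm:bdg} applies.
\end{proof}

Our main construction uses the following two ingredients.

\begin{theorem}[Decodable PCPs \cite{GMWZ25}]\label{thm:dpcp}
For every $\eps>0$ there is an integer $L$ such that, for every finite alphabet $\Sigma_0$, the following holds for some finite alphabet $\Sigma_1$. Let $\mathcal L\subseteq\Sigma_0^N$ be decided by a circuit of size $S\ge N$. There are proofs $\Pi(w)\in\Sigma_1^{\tO(S)}$ for $w\in\mathcal L$, and a randomized non-adaptive $2$-query procedure $\Read$ with outputs in $\Sigma_0\cup\{\bot\}$, such that:
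\begin{enumerate}
\item $\Read(t,\Pi(w))=w_t$ with probability $1$, for all $w\in\mathcal L$ and all positions $t$.
\item For every string $\widetilde\Pi$ there is a list of at most $L$ words of $\mathcal L$ such that, for uniform $t$,
\[
\Pr\big[\Read(t,\widetilde\Pi)\notin\{\bot\}\cup\{w_t: w\text{ is in the list}\}\big]\le\eps .
\]
\end{enumerate}
\end{theorem}

In the terminology of \cite{GMWZ25}, $\Read$ samples a constraint from the decoding distribution of $t$. It returns $\bot$ if the constraint fails, and applies the decoding map otherwise. Note that $L$ does not depend on $\Sigma_0$.

\begin{lemma}[\cite{GI05}]\label{lem:base}
For every $\eta>0$ there are an integer $\rho$ and an alphabet $\Gamma$ such that, for every $k$, some code $E\colon\zo^k\to\Gamma^{\rho k}$ has relative distance at least $1-\eta$ and encoding circuits of size $\tO(k)$.
\end{lemma}

To get length exactly $\rho k$, repeat cyclically a linear-length code of distance $1-\eta/2$. We take $0,1\in\Gamma$, and use the repetition code when $k=1$.

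\section{Lower Bounds for RLDCs}\label{sec:lower}

We prove Theorem~\ref{thm:main} through the following intermediate notion.

\begin{definition}\label{def:cert}
A code $C\colon\zo^n\to\Sigma^m$ is $(d,\gamma,\lambda,T)$-\emph{certifiable} if there are a set $G\subseteq[n]\times\zo^n$ of density at least $\gamma$, maps $\pi_i\colon\zo^n\to\zo^\lambda$, and randomized verifiers $V_i(\pi,y)$ such that:
\begin{enumerate}
\item $V_i$ reads all of $\pi$ and at most $d$ positions of $y$. The distribution of these positions depends only on $i$, and each position is read with probability at most $d/T$.
\item If $(i,x)\in G$, then $V_i(\pi_i(x),C(x))$ accepts with probability at least $0.9$.
\item If $x'_i\ne x_i$, then $V_i(\pi_i(x),C(x'))$ accepts with probability at most $0.1$.
\end{enumerate}
\end{definition}

\subsection{Finding a thin window}

Let $C$ and $W$ be as in Theorem~\ref{thm:main}. Since $s<c$, the map $C$ is injective. The theorem is therefore vacuous for bounded $m$, and we assume that $m$ is large. We also assume that $\Dec$ always reads exactly $q$ distinct positions.

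A \emph{transcript} $\omega$ lists the queries, the answers and the output of a run. Let $\nu_i$ be the distribution of the transcript of $\Dec(i,\cdot)$ when each query is answered by a fresh uniform symbol, and put $Z=|\Sigma|^q$. For every word $y$ and every set $\mathcal E$ of transcripts,
\begin{equation}\label{eq:nu}
\Pr[\text{the transcript of }\Dec(i,y)\text{ lies in }\mathcal E]
=Z\cdot\nu_i(\omega\in\mathcal E\text{ and }\omega\text{ agrees with }y).
\end{equation}
Let $p_i(j)$ be the probability under $\nu_i$ that $j$ is queried, so that $\sum_jp_i(j)=q$. Define
\[
H_i(T)=\{j: p_i(j)>q/T\},\qquad T_w=(\delta m)^{w/W},\qquad M_{i,w}=H_i(T_w)\setminus H_i(T_{w-1}).
\]
Then $|H_i(T)|\le T$, and the \emph{windows} $M_{i,1},\dots,M_{i,W}$ are disjoint subsets of $H_i(\delta m)$. A transcript for $i$ is $w$-\emph{thin} if it has at most one query in $M_{i,w}$. Let $\theta_w(i,x)$ be the probability that $\Dec(i,C(x))$ outputs $x_i$ and has a $w$-thin transcript. Set
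\[
\eta=\frac{(2W+1-q)c-(2W+1)s}{4W}.
\]
The assumption on $W$ says that $\eta>0$.

\begin{lemma}\label{lem:window}
For some $w\in[W]$, the set $G=\{(i,x):\theta_w(i,x)\ge s+\eta\}$ has density at least $\eta$.
\end{lemma}

\begin{proof}
Fix $(i,x)$ and let $c'=\Pr[\Dec(i,C(x))=x_i]\ge c$. Choose any $x'$ with $x'_i\neq x_i$, and let $y$ equal $C(x)$ on $H_i(\delta m)$ and $C(x')$ elsewhere. A run on $C(x)$ that stays inside $H_i(\delta m)$ is also a run on $y$. Since $y$ is within distance $\delta m$ of $C(x')$, the runs of this kind that output $x_i$ have total probability at most $s$.

Now count queries over all runs on $C(x)$ that output $x_i$. A run that is not $w$-thin has at least two queries in $M_{i,w}$, so
\[
qc'\ \ge\ 2\sum_{w=1}^W\big(c'-\theta_w(i,x)\big)+(c'-s).
\]
Hence $2\sum_w\theta_w(i,x)\ge(2W+1-q)c-s=2W(s+2\eta)$. Some $w$ therefore has $\E_{i,x}\theta_w(i,x)\ge s+2\eta$. The lemma follows because $\theta_w\le1$.
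\end{proof}

\subsection{Removing the window}

\begin{lemma}\label{lem:verifier}
For $w$ as in Lemma~\ref{lem:window}, the code $C$ is $(d,\eta,\lambda,T_w)$-certifiable with $d=O(1)$ and $\lambda=O(T_{w-1})$.
\end{lemma}

\begin{proof}
Fix $i$, and split $[m]$ into $K=H_i(T_{w-1})$, $M=M_{i,w}$ and $J=[m]\setminus H_i(T_w)$. The certificate is $\pi_i(x)=(x_i,C(x)[K])$, which has $O(T_{w-1})$ bits. For a certificate $\pi=(b,\sigma)$ and a word $y$, define
\[
\Phi(\pi,y)=\max_{h\in\Sigma^M}\ \nu_i\big(\omega\text{ is $w$-thin, outputs $b$, and agrees with }(\sigma,h,y[J])\big).
\]
If $(i,x)\in G$, then taking $h=C(x)[M]$ in \eqref{eq:nu} gives
\begin{equation}\label{eq:yes}
\Phi(\pi_i(x),C(x))\ge(s+\eta)/Z.
\end{equation}
Every word $(\sigma,h,C(x')[J])$ is within distance $T_w\le\delta m$ of $C(x')$. So if $x'_i\ne x_i$, then
\begin{equation}\label{eq:no}
\Phi(\pi_i(x),C(x'))\le s/Z.
\end{equation}

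It remains to estimate $\Phi$. If $\omega$ has exactly one query in $M$, let $v(\omega)$ be that query, and otherwise let $v(\omega)=*$. Sample $\omega\sim\nu_i$ and put $v=v(\omega)$. Then sample $\omega_1,\dots,\omega_D$ independently from $\nu_i$ conditioned on $v(\cdot)=v$. For $a\in\Sigma$, let $X_a$ be the fraction of these $D$ transcripts that are $w$-thin, output $b$, agree with $\sigma$ and $y[J]$, and, if $v\ne*$, have answer $a$ at $v$.

A thin transcript involves at most one coordinate of $h$. The maximum defining $\Phi$ can thus be taken separately in each coordinate, which gives
\[
\Phi(\pi,y)=\E_v\max_{a\in\Sigma}\E[X_a\mid v].
\]
Given $v$, each $X_a$ has variance at most $1/D$. Hence the mean of $X=\max_aX_a$ is within $|\Sigma|/\sqrt D$ of $\Phi(\pi,y)$. Choose the constant $D$ so that this difference is at most $\eta/(4Z)$.

The verifier averages $D'$ independent copies of $X$ and accepts if the result exceeds $(s+\eta/2)/Z$. By \eqref{eq:yes}, \eqref{eq:no} and Chebyshev's inequality, a constant $D'$ gives conditions 2 and 3 of Definition~\ref{def:cert}.

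The verifier reads only the positions of $J$ that occur in the transcripts $\omega_l$. There are at most $d=qDD'$ of them, and their distribution depends only on $i$. Each $\omega_l$ has marginal distribution $\nu_i$. So a position $j\in J$ is read with probability at most $DD'p_i(j)\le d/T_w$.
\end{proof}

\subsection{Removing the certificates}

\begin{lemma}\label{lem:core}
Let $C\colon\zo^n\to\Sigma^m$ be $(d,\gamma,\lambda,T)$-certifiable, with $\lambda\ge1$ and $1\le T\le m$. Then there is a binary $(d,\Omega(1),1/2+\Omega(1))$-LDC of length $O(m)$ that encodes $\lfloor\Omega(nT/(\lambda m))\rfloor$ bits. The implied constants depend only on $d,\gamma,|\Sigma|$.
\end{lemma}

\begin{proof}
We may take $\gamma$ to be the exact density of $G$. Append to $\pi_i(x)$ one bit that records whether $(i,x)\in G$. The verifier ignores this bit.

\emph{Balancing the positions.} Let $u_i(j)$ be the probability that $V_i$ reads $j$, and let $u(j)=\E_iu_i(j)$. Replace position $j$ by $1+\lfloor m\,u(j)\rfloor$ copies, and let the verifiers read a uniform copy. The new length is at most $(d+1)m$. We keep $m$ for the old length and reuse the names $C,u_i,u$. Now
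\begin{equation}\label{eq:load}
u_i(j)\le d/T,\qquad u(j)\le1/m,\qquad \textstyle\sum_ju(j)\le d.
\end{equation}

\emph{The new code.} Set
\[
g=\lceil m/T\rceil,\qquad\beta=(\gamma/20)^2,\qquad\ell=\Big\lfloor\frac{\beta n}{g(\lambda+1)}\Big\rfloor,
\]
and assume $\ell\ge1$. Choose a uniform $x\in\zo^n$ and tuples $I_1,\dots,I_\ell\in[n]^g$, all uniform and independent. For each $z\in\zo^\ell$, choose $x^z$ uniformly from the set
\[
\{x'\in\zo^n:\ \pi_i(x')=\pi_i(x)\text{ for every $a$ with $z_a=1$ and every entry $i$ of $I_a$}\}.
\]
This set contains $x$, so it is nonempty. Encode $z$ by $F(z)=C(x^z)$.

The decoder $A_a$ has $x$ and $I_a$ hard-wired. Given $y$, it picks a uniform entry $i$ of $I_a$. It outputs $1$ if $(i,x)\in G$ and $V_i(\pi_i(x),y)$ accepts, and it outputs $0$ otherwise. We fix $z$ and $a$, and bound $\Pr[A_a(F(z))=1]$ over all the random choices above.

\emph{The case $z_a=1$.} With probability $\gamma$ we have $(i,x)\in G$. Since $\pi_i(x^z)=\pi_i(x)$, the appended bit shows that $(i,x^z)\in G$ as well. Condition 2 for $x^z$ gives
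\[
\Pr[A_a(F(z))=1]\ge0.9\gamma .
\]

\emph{The case $z_a=0$.} Condition on all tuples other than $I_a$. Let $Y=Y(x)$ be the list of certificates that $x^z$ must preserve. It has at most $\ell g(\lambda+1)\le\beta n$ bits. Given $Y$, the strings $x$ and $x^z$ are independent and identically distributed. The index $i$ is uniform and independent of both.

Put $e_j(Y)=|\Pr[x_j=1\mid Y]-1/2|$. A bit with bias $e$ has entropy at most $1-2e^2$, so
\[
n-\beta n\ \le\ \mathrm H(x\mid Y)\ \le\ \sum_{j=1}^n\mathrm H(x_j\mid Y)\ \le\ n-2\sum_{j=1}^n\E\,e_j(Y)^2 .
\]
Thus $\E\,e_i(Y)\le\sqrt\beta=\gamma/20$. Given $i$ and $x$, the event $x^z_i=x_i$ has probability at most $1/2+e_i(Y)$. Hence
\[
\Pr[(i,x)\in G\text{ and }x^z_i=x_i]\le\gamma/2+\gamma/20 .
\]
When $x^z_i\ne x_i$, condition 3 bounds the acceptance probability by $0.1$. Therefore
\[
\Pr[A_a(F(z))=1]\le0.1\gamma+0.9\,(\gamma/2+\gamma/20)\le0.6\gamma .
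\]
For uniform $z$, the two cases give $\Pr[A_a(F(z))=z_a]\ge1/2+0.15\gamma$.

\emph{Smoothness.} The decoder $A_a$ reads $j$ with probability at most $U_a(j)=\frac1g\sum_{i\in I_a}u_i(j)$, where entries are counted with multiplicity. The entries are independent, so \eqref{eq:load} gives
\[
\E\,U_a(j)^2\ \le\ u(j)^2+\frac{d}{gT}\,u(j)\ \le\ \frac{d+1}{m}\,u(j).
\]
Let $\Lambda=20d(d+1)/\gamma$, and call $j$ \emph{overloaded} for $a$ if $U_a(j)>\Lambda/m$. The probability that $A_a$ selects an overloaded position is at most
\[
\E\sum_{j\text{ overloaded}}U_a(j)\ \le\ \frac m\Lambda\sum_j\E\,U_a(j)^2\ \le\ \frac\gamma{20}.
\]
In that event, let $A_a$ output $0$ without reading anything. Every $A_a$ is now $(d,(d+1)\Lambda)$-smooth, and the success probability is still at least $1/2+\gamma/10$.

Fix $x$, the tuples, and all the strings $x^z$ so that this bound holds on average over $a$ and $z$. Since $\ell=\lfloor\Omega(nT/(\lambda m))\rfloor$, Lemma~\ref{lem:avg} completes the proof.
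\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:core} to the verifiers of Lemma~\ref{lem:verifier}. We have $T/\lambda=\Omega(T_w/T_{w-1})=\Omega(m^{1/W})$, so the resulting LDC encodes $\lfloor\Omega(n/m^{1-1/W})\rfloor$ bits.
\end{proof}

\section{Hamming and Insdel RLDC Constructions}\label{sec:upper}

\subsection{Decoding from one reliable symbol}

\begin{lemma}\label{lem:chain}
Let $r\ge1$ and $\eps>0$ be constants. For $x\in\zo^n$ there are encodings $E(x)\in\Gamma^N$ and $\Pi(x)$ over constant alphabets, with $N=O(n)$ and $|\Pi(x)|=\tO(n^{1+1/r})$. There is also a procedure $\Chain$ that makes $2r$ non-adaptive queries to its last argument, such that for all $x$ and $i$:
\begin{enumerate}
\item $\Chain(i,t,E(x)_t,\Pi(x))=x_i$ with probability $1$, for every position $t$.
\item For every $\widetilde\Pi$ and uniform $t$, $\Pr[\Chain(i,t,E(x)_t,\widetilde\Pi)=1-x_i]\le\eps$.
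\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be given by Theorem~\ref{thm:dpcp} with error $\eps/(2r)$. Let $E$ denote the codes of Lemma~\ref{lem:base} with $\eta=\eps/(2rL)$.

\emph{Encoding.} Pad $x$ to length $b^r$, where $b=\lceil n^{1/r}\rceil$. For $0\le j\le r$, cut its coordinates into $b^j$ consecutive \emph{level-$j$ blocks} of size $k_j=b^{r-j}$. Put $N_j=\rho k_j$ and $N=N_0$, and number positions from $0$.

For $j\ge1$, let $B'$ be a level-$j$ block inside the level-$(j-1)$ block $B$. For $v\in\zo^B$, define the word $w(v)$ of length $N_{j-1}$ by
\[
w(v)_t=\big(E(v)_t,\ E(v[B'])_{t\bmod N_j},\ v_{t\bmod k_{j-1}}\big).
\]
These words form a language with circuits of size $\tO(k_{j-1})$: read $v$ from the third components and recompute $w(v)$. Let $\Pi_{B'}$ be the proof of $w(x[B])$ given by Theorem~\ref{thm:dpcp}. The string $\Pi(x)$ is the concatenation of all these proofs. Its length is $\sum_jb^j\,\tO(b^{r-j+1})=\tO(n^{1+1/r})$.

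\emph{Decoding.} On input $(i,t,a,\widetilde\Pi)$, let $B_j$ be the level-$j$ block containing $i$, and set $t_j=t\bmod N_j$ and $a'_0=a$. For each $j\in[r]$, run $\Read(t_{j-1},\widetilde\Pi_{B_j})$, obtaining $\bot$ or a triple $(a_j,a'_j,\cdot)$. Output $a'_r$ if no call returned $\bot$, $a_j=a'_{j-1}$ for all $j$, and $a'_r\in\zo$. Otherwise output $\bot$.

\emph{Analysis.} Write $a^*_j=E(x[B_j])_{t_j}$, so that $a^*_0=E(x)_t$ and $a^*_r=x_i$. On the honest proof $(a_j,a'_j)=(a^*_{j-1},a^*_j)$, which gives the first claim.

Suppose instead that $a=a^*_0$ and the output is $1-x_i$. The first $j$ with $a'_j\ne a^*_j$ has $a_j=a^*_{j-1}$. We bound the probability of this pair of events for a fixed $j$. The position $t_{j-1}$ is uniform, so the returned triple falls outside the list of $\widetilde\Pi_{B_j}$ with probability at most $\eps/(2r)$. Otherwise it equals $w(v)_{t_{j-1}}$ for a listed word $w(v)$. Then $a'_j\ne a^*_j$ forces $v\ne x[B_{j-1}]$, while $a_j=a^*_{j-1}$ says that $E(v)$ and $E(x[B_{j-1}])$ agree at $t_{j-1}$. This has probability at most $L\eta=\eps/(2r)$. Summing over $j$ gives the second claim.
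\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
(a) The codeword consists of $\Pi(x)$ and just enough copies of $E(x)$ to fill at least half of it. The decoder picks a uniform $t$, reads position $t$ of a uniform copy, and runs $\Chain$. The symbol it reads is corrupted with probability at most $2\delta$, so the error is at most $\eps+2\delta$. Take $\eps=s/2$ and $\delta=s/4$.

(b) Use the same code, with $x$ itself appended to $\Pi(x)$. Consider the decoder of part (a), followed by a check that $a'_r$ equals the stored bit $i$. Its queries form $r+1$ pairs. Pair $0$ consists of the symbol of $E(x)$ and the stored bit, and pair $j$ consists of the two queries of the $j$-th call to $\Read$. It makes $r+1$ equality checks, and each involves two cyclically consecutive pairs. A check fails if one of its calls returned $\bot$.

The new decoder performs only a uniformly random cyclic interval of $h\le r+1$ checks. It outputs the stored bit if they all pass, and $\bot$ otherwise. This takes at most $2(h+1)+1\le q$ queries. It can err only if the stored bit is $1-x_i$. In that case, by part (a), one of the $r+1$ checks fails except with probability $\eps+2\delta$. A given check is selected with probability $h/(r+1)>1-s$. So the error is at most $s$ when $\eps$ and $\delta$ are small enough.
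\end{proof}

\subsection{Insertions and deletions}

A substitution is one deletion and one insertion, so every Insdel RLDC is a Hamming RLDC with the same parameters. Over constant alphabets, the reverse direction costs neither queries nor length.

\begin{lemma}\label{lem:insdel}
A $(q,\delta,c,s)$-RLDC over $\Sigma$ yields a $(q,\delta/4,c,s)$-Insdel RLDC of the same length over an alphabet of size $|\Sigma|\cdot2^{O(1/\delta)}$.
\end{lemma}

\begin{proof}
Choose $\mu\in\Delta^m$ uniformly, where $|\Delta|>4^{2/\delta}$. Consider an increasing partial map $f$ on $[m]$ with no fixed points and with domain of size $k\ge\delta m/2$. The pairs $\{j,f(j)\}$ form a forest, so $\mu_{f(j)}=\mu_j$ holds on the whole domain with probability $|\Delta|^{-k}<4^{-m}$. There are at most $4^m$ such maps. Fix a $\mu$ for which none of them has this property.

Replace $C(x)_j$ by $(C(x)_j,\mu_j)$. The new decoder simulates $\Dec$ on first components. It outputs $\bot$ if a query $j$ returns a blank or a second component other than $\mu_j$.

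Let $y$ arise from at most $\delta m/2$ insertions and deletions. For $j\in[m]$, let $\hat y_j$ be the first component of $y_j$ if $y_j$ exists and carries $\mu_j$, and let $\hat y_j=C(x)_j$ otherwise. If $\hat y_j\ne C(x)_j$, then $y_j$ was either inserted or moved from another position with the same marker. Each case accounts for at most $\delta m/2$ positions. The new decoder outputs $\bot$ or $\Dec(i,\hat y)$, so it errs with probability at most $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Under the hypothesis, Theorem~\ref{thm:main} gives $n\le m^{1-1/W+o(1)}$. This means $m\ge n^{1+1/(W-1)-o(1)}$ if $W\ge2$, and $m=n^{\omega(1)}$ if $W=1$.

For (a), the condition $s/c<s_q$ allows $W=\lceil q/2\rceil$. Theorem~\ref{thm:upper}(a) with $r=W-1$ matches the bound. For (b), the least admissible $W$ is $q/(2(1-s/c))+O(1)$. Theorem~\ref{thm:upper}(b) with error $s/c$ gives $r=W+O(1)$. Run its decoder with probability $c$, and output $\bot$ otherwise. Lemma~\ref{lem:insdel} and the observation preceding it transfer both parts to Insdel RLDCs.
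\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
By Lemmas~\ref{lem:kt} and~\ref{lem:avg}, the exponent $1+2/(q-2)$ of Theorem~\ref{thm:ldclb} is a lower bound over every constant alphabet. Theorem~\ref{thm:upper} gives the exponent $1+2/(q-1)$ for odd $q$, and $1+(2(1-s)+o(1))/q$ for large $q$.
\end{proof}

\subsection{Shorter RLDCs from polynomial-length LDCs}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
If the hypothesis fails, then for infinitely many $B$ there is a constant-query LDC $C_0\colon\zo^B\to\zo^M$ with $M\le B^{O(1)}$. Apply Lemma~\ref{lem:kt} and pad with uniform dummy queries. The decoder then makes exactly $d$ non-adaptive queries and succeeds on codewords with probability at least $1/2+\eps_0$. A uniformly chosen one of its queries equals any given position with probability at most $\Lambda/M$. Here $d,\eps_0,\Lambda$ are constants.

Put $\eps=\min(1-c,s/4)$. Split a message of length $n=Bn'$ into parts $x^1,\dots,x^B$ of length $n'$, and apply Lemma~\ref{lem:chain} to each. If $r=0$, take $n'=1$, let $E$ be the identity, and omit $\Pi$ and $\Chain$. View the symbols of $\Gamma$ as bit strings.

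\emph{Encoding.} For each $t$, encode the column $(E(x^1)_t,\dots,E(x^B)_t)$ by applying $C_0$ to each bit position separately. This gives a word $y^t$ of length $M$ over a constant alphabet. Let $R$ be a large odd constant. The \emph{short table} of $t$ has one entry for each tuple in $[M]^R$, listing the symbols of $y^t$ at those positions. The \emph{long table} of $t$ does the same for $[M]^{dR}$. The codeword consists of all $\Pi(x^\beta)$, all long tables, and just enough copies of the short tables to fill at least half of it.

\emph{Decoding.} To decode a bit of $x^\beta$, pick a uniform $t$ and sample $R$ independent runs of the decoder of $C_0$ for index $\beta$. Read the long-table entry that contains all their queries. Choose one query from each run uniformly, and read the corresponding entry from a uniform copy of the short table. If the two entries conflict, output $\bot$. Otherwise compute the outputs of the runs from the long entry, and take majorities to obtain a guess for $E(x^\beta)_t$. Pass the guess to $\Chain$. This uses $2r+2$ queries.

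\emph{Analysis.} For large $R$, with probability at least $1-\eps$, a $1/2+\eps_0/2$ fraction of the runs are correct on the true symbols, in every bit position. This gives completeness. In that event, a long entry that produces a wrong guess must be false in at least $\eps_0R/2$ runs. It then agrees with the true short entry with probability at most $(1-1/d)^{\eps_0R/2}\le\eps$. The short entry is corrupted with probability at most $2\Lambda^R\delta$, which is at most $\eps$ for small $\delta$. A correct guess leads to a wrong output with probability at most $\eps$. The total error is at most $4\eps\le s$.

The tables of one column have size at most $B^k$ for a constant integer $k$, which settles $r=0$. For $r\ge1$, take $n'=B^{rk}$. Then
\[
m=O(n'B^k)+B\cdot\tO(n'^{\,1+1/r})=\tO\big(n^{1+1/r}/B^{1/r}\big),
\]
and $B=n^{1/(1+rk)}$.
\end{proof}

\section{The Phase Transition for Binary RLDCs}\label{sec:binary}

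\subsection{Small error implies an LDC}

\begin{proof}[Proof of Theorem~\ref{thm:binary}(a)]
Fix $i$, and call a position \emph{heavy} if it is queried with probability more than $q/(\delta m)$, and \emph{light} otherwise. At most $\delta m$ positions are heavy. Choose $x$ and $x'$ independently and uniformly, subject to $x_i=0$ and $x'_i=1$. Let $y$ equal $C(x')$ on heavy positions and $C(x)$ on light ones. Then $\Pr[\Dec(i,y)=1]\le s$.

Fix the decoder's coins, and let $Q_H$ and $Q_L$ be its heavy and light queries. Let $\mu_b$ be the distribution of $(C(v)[Q_H],C(v)[Q_L])$ for uniform $v$ with $v_i=b$, and let $\mu_b^H,\mu_b^L$ be its marginals. The view of $y$ has distribution $\mu_1^H\times\mu_0^L$. By perfect completeness, the decoder outputs $1$ on the support $S$ of $\mu_1$. Moreover,
\[
(\mu_1^H\times\mu_1^L)(S)\ \ge\ \sum_{(h,l)\in S}\mu_1^H(h)\,\mu_1(h,l)\ =\ \sum_h\mu_1^H(h)^2\ \ge\ 2^{-|Q_H|}.
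\]
By symmetry the same quantity is at least $2^{-|Q_L|}$, and hence at least $2^{-\lfloor q/2\rfloor}$.

Let $\tau$ be the total variation distance between $\mu_0^L$ and $\mu_1^L$. Averaging over the coins gives $s\ge2^{-\lfloor q/2\rfloor}-\E\tau$. Now consider the decoder that reads only $Q_L$ and outputs the likelier value of bit $i$. It is $(q,q/\delta)$-smooth, and on a uniform message it succeeds with probability $(1+\E\tau)/2=1/2+\Omega(1)$. Lemma~\ref{lem:avg} gives the LDC, and Theorem~\ref{thm:ldclb} gives the cubic bound.
\end{proof}

\subsection{A six-query construction}

We use two further known results. First, there are binary linear non-adaptive $(q_0,\delta_0,1,1/3)$-RLDCs $C_0\colon\F_2^n\to\F_2^{m_0}$ with constant $q_0,\delta_0$ and $m_0=n^{O(1)}$ \cite{BGH06}. Second, if a two-prover game has value at most $1-\Omega(1)$ and answers of bounded length, then its $R$-fold parallel repetition has value $2^{-\Omega(R)}$ \cite{Raz98}.

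\begin{proof}[Proof of Theorem~\ref{thm:binary}(b)]
Fix $i$, and define the heavy and light positions of $C_0$ as above. For a query set $Q$, which we take to have size $q_0$, let $A_Q=\{C_0(x)[Q]:x\in\F_2^n\}$. By perfect completeness there is a linear functional $\xi$ on $A_Q$ with $\xi(C_0(x)[Q])=x_i$, and the decoder outputs $\xi(a)$ on the view $a\in A_Q$.

\emph{A game.} Sample $Q$ as the decoder does, and a uniform $j\in Q$. The first prover receives $Q$ and answers $a\in\F_2^Q$. The second receives $j$ and answers a bit. They win if that bit equals $a_j$ and $a$ is \emph{valid}, meaning that $a\in A_Q$, $\xi(a)=1$, and $a$ vanishes on light positions.

We may assume that the second prover's strategy $w$ vanishes on light positions, so it is within distance $\delta_0m_0$ of $C_0(0)$. Then $w[Q]$ is valid with probability at most $1/3$, and the game has value at most $1-2/(3q_0)$. Apply parallel repetition and a union bound over sets of coordinates. For a small constant $\theta>0$, the provers win at least $(1-\theta)R$ of $R$ parallel games with probability $2^{-\Omega(R)}$.

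\emph{Encoding.} Let $R$ be a large constant. For each $i$ and each tuple $u=(Q_1,\dots,Q_R)$ of query sets for $i$, let $A_u$ be the space of tuples $a=(a^1,\dots,a^R)\in\prod_lA_{Q_l}$ on which all $\xi(a^l)$ are equal. Call their common value $\xi(a)$. Store the table $B_u$ that lists $f(C_0(x)[Q_1],\dots,C_0(x)[Q_R])$ for all linear functionals $f$ on $A_u$. For each $v=(j_1,\dots,j_R)\in[m_0]^R$, store the table $F_v(g)=\sum_lg_lC_0(x)_{j_l}$ for $g\in\F_2^R$. Repeat the collection of tables $F_v$ until it fills at least half of the codeword. This code is linear and has polynomial length.

\emph{Decoding.} Given $u$, a \emph{plain probe} picks uniform $j_l\in Q_l$ and $g\in\F_2^R$, and reads $F_v(g)$ from the first copy. It returns this bit and the functional $\phi(a)=\sum_lg_la^l_{j_l}$. A \emph{safe probe} is similar. Whenever $j_l$ is heavy, it sets $g_l=0$, omits that term from $\phi$, and replaces $j_l$ by a uniform element of $[m_0]$. It reads from a uniform copy. Averaged over $u$, a safe probe reads each position with probability $O_R(1/m)$.

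The decoder samples $u$ as $R$ independent query sets, and a uniform functional $f$ on $A_u$. It makes three independent probes, with results $(\phi_k,r_k)$ for $k=0,1,2$. With probability $1/2$, probe $0$ is plain and the other two are safe. Otherwise probe $0$ is safe and the other two are plain. It also reads
\[
b_0=B_u(f),\qquad b_1=B_u(f+\phi_0+\phi_1),\qquad b_2=B_u(f+\phi_0+\phi_2+\xi).
\]
If $b_0+b_1+r_0+r_1\ne0$, it outputs $\bot$. Otherwise it outputs $b_1+b_2+r_1+r_2$. On a codeword, the check passes and the output is $x_i$.

\emph{Analysis.} By linearity we may assume $x=0$. At a cost of $O_R(\delta)$ in the error, we may replace the answers to safe probes by $0$. Let $\widehat B_u$ and $\widehat F_v$ be the Fourier coefficients of the received tables, viewed as $\pm1$-valued functions. For $a\in A_u$, write $a_v=(a^l_{j_l})_l$. The mean of $(-1)^{\phi(a)+r}$ equals
\[
p(a)=\Pr[a^l_{j_l}=0\text{ whenever $j_l$ is light}]\qquad\text{or}\qquad p'(a)=\E_v\widehat F_v(a_v),
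\]
for a safe or a plain probe respectively. Let $\kappa_0(a)$ and $\kappa_1(a)$ be these means for probes $0$ and $1$.

Put $X=(-1)^{b_0+b_1+r_0+r_1}$ and $Y=(-1)^{b_1+b_2+r_1+r_2}$. The error is $\E(1+X)(1-Y)/4$. Given $u$ and the types of the probes,
\[
\E X=\sum_a\widehat B_u(a)^2\kappa_0\kappa_1,\quad
\E Y=\sum_a\widehat B_u(a)^2(-1)^{\xi(a)}\kappa_1^2,\quad
\E XY=\sum_a\widehat B_u(a)^2(-1)^{\xi(a)}\kappa_0\kappa_1 .
\]
So the error is an average over $a$ with weights $\widehat B_u(a)^2$. An $a$ with $\xi(a)=0$ contributes $(1-\kappa_1^2)/4\le1/4$. After averaging over the two choices of types, an $a$ with $\xi(a)=1$ contributes
\[
\frac14\Big(1+2pp'+\frac{p^2+p'^2}2\Big)\ \le\ \frac38+p\,|p'|,
\]
where we used $p^2+p'^2\le1+p^2p'^2$.

It remains to bound $\E_u\sum_{\xi(a)=1}\widehat B_u(a)^2p(a)|p'(a)|$. If more than $\theta R$ components of $a$ are nonzero on a light position, then $p(a)\le(1-1/q_0)^{\theta R}$. By Cauchy--Schwarz, the remaining $a$ contribute at most
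\[
\Big(\E_{u,v}\sum_{\text{remaining }a}\widehat B_u(a)^2\,\widehat F_v(a_v)^2\Big)^{1/2}.
\]
Let the provers answer according to the distributions $\widehat B_u^2$ and $\widehat F_v^2$. The expression in parentheses is at most the probability that they win at least $(1-\theta)R$ games, which is $2^{-\Omega(R)}$. The total error is at most $3/8+2^{-\Omega(R)}+O_R(\delta)$. Choose $R$ large, and then $\delta$ small.
\end{proof}

\begin{thebibliography}{GMWZ25}\small
\bibitem[AGKM23]{AGKM23} O. Alrabiah, V. Guruswami, P. Kothari, P. Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. STOC 2023.
\bibitem[AS21]{AS21} V. Asadi, I. Shinkar. Relaxed locally correctable codes with improved parameters. ICALP 2021.
\bibitem[BBC+23]{BBC23} A. Block, J. Blocki, K. Cheng, E. Grigorescu, X. Li, Y. Zheng, M. Zhu. On relaxed locally decodable codes for Hamming and insertion-deletion errors. CCC 2023.
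\bibitem[BDG19]{BDG19} J. Bri\"et, Z. Dvir, S. Gopi. Outlaw distributions and locally decodable codes. Theory of Computing 15, 2019.
\bibitem[BGH+06]{BGH06} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J. Comput. 36(4), 2006.
\bibitem[BHKL25]{BHKL25} A. Basu, J.-T. Hsieh, P. Kothari, A. Lin. Improved lower bounds for all odd-query locally decodable codes. FOCS 2025.
\bibitem[BPP26]{BPP26} M. Ball, V. Podolskii, M. Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483.
\bibitem[CLM26]{CLM26} K. Cheng, X. Li, S. Mao. When relaxation does not help: RLDCs with small soundness yield LDCs. arXiv:2603.03717.
\bibitem[DGL21]{DGL21} M. Dall'Agnol, T. Gur, O. Lachish. A structural theorem for local algorithms with applications to coding, testing, and privacy. SODA 2021.
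\bibitem[DH13]{DH13} I. Dinur, P. Harsha. Composition of low-error 2-query PCPs using decodable PCPs. SIAM J. Comput. 42(6), 2013.
\bibitem[Efr12]{Efr12} K. Efremenko. 3-query locally decodable codes of subexponential length. SIAM J. Comput. 41(6), 2012.
\bibitem[GGS25]{GGS25} G. Goldberg, T. Gur, S. Saraogi. Nearly tight lower bounds for relaxed locally decodable codes via robust daisies. arXiv:2511.21659.
\bibitem[GGS26]{GGS26} G. Goldberg, T. Gur, S. Saraogi. Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz--Thompson estimator. arXiv:2611.04678.
\bibitem[GI05]{GI05} V. Guruswami, P. Indyk. Linear-time encodable/decodable codes with near-optimal rate. IEEE Trans. Inf. Theory 51(10), 2005.
\bibitem[GKMM25]{GKMM25} E. Grigorescu, V. Kumar, P. Manohar, G. Mon. Relaxed vs.\ full local decodability with few queries: equivalence and separations for linear codes. arXiv:2511.02633.
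\bibitem[GL21]{GL21} T. Gur, O. Lachish. On the power of relaxed local decoding algorithms. SIAM J. Comput. 50(2), 2021.
\bibitem[GMWZ25]{GMWZ25} T. Gur, D. Minzer, G. Weissenberg, K. Z. Zheng. 3-query RLDCs are strictly stronger than 3-query LDCs. arXiv:2512.12960.
\bibitem[GR18]{GR18} T. Gur, R. Rothblum. Non-interactive proofs of proximity. Comput. Complexity 27(1), 2018.
\bibitem[H\aa s01]{Has01} J. H\aa stad. Some optimal inapproximability results. J. ACM 48(4), 2001.
\bibitem[HKM+25]{HKM25} J.-T. Hsieh, P. Kothari, S. Mohanty, D. Munh\'a Correia, B. Sudakov. Small even covers, locally decodable codes and restricted subgraphs of edge-colored Kikuchi graphs. IMRN, 2025.
\bibitem[HS17]{HS17} B. Haeupler, A. Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. STOC 2017.
\bibitem[JM25]{JM25} O. Janzer, P. Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. FOCS 2025.
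\bibitem[KdW04]{KdW04} I. Kerenidis, R. de Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. J. Comput. Syst. Sci. 69(3), 2004.
\bibitem[Kho01]{Kho01} S. Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. FOCS 2001.
\bibitem[KT00]{KT00} J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
\bibitem[MR10]{MR10} D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. J. ACM 57(5), 2010.
\bibitem[Raz98]{Raz98} R. Raz. A parallel repetition theorem. SIAM J. Comput. 27(3), 1998.
\bibitem[Yek08]{Yek08} S. Yekhanin. Towards 3-query locally decodable codes of subexponential length. J. ACM 55(1), 2008.
\end{thebibliography}

\end{document}
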